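\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\rad}{\operatorname{rad}}

\begin{document}

\title{The Manin--Peyre conjecture for biquadratic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Manin--Peyre conjecture for every smooth hypersurface of bidegree $(2,2)$ in $\PP^{m-1}\times\PP^{n-1}$ over $\QQ$ with $m,n\geq 13$. The best previous result, due to Browning and Hu, requires $m=n>35$. The main step is a Hardy--Littlewood formula for the fibres of a quadric bundle, valid on average as soon as the variables reach the square root of the coefficients. To prove it we bound the theta functions of the fibres by counting points modulo the radical of a denominator, and we combine this with a moment estimate on the space of lattices.
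\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $m,n\geq 13$ and let $F\in\ZZ[x_1,\dots,x_m,y_1,\dots,y_n]$ be a form of bidegree $(2,2)$. Write
\[
F(x,y)=\tfrac12\,y^tM(x)y=\tfrac12\,x^tM^*(y)x
\]
with symmetric matrices $M(x)$ and $M^*(y)$. Throughout the paper we assume that the hypersurface
\[
Z:=\{F=0\}\subset\PP^{m-1}\times\PP^{n-1}
\]
is smooth, so that $\nabla F(x,y)\neq0$ for all nonzero complex vectors $x$ and $y$. Let $Z^\circ\subseteq Z$ be the open set on which $M(x)$ and $M^*(y)$ both have rank at least $13$. It is dense by Corollary \ref{cor:dim} below.

\subsection{An asymptotic formula}
Fix norms $\|\cdot\|$ on $\RR^m$ and $\RR^n$ and put
\[
H(x,y):=\|x\|^{m-2}\|y\|^{n-2}.
\]
Evaluated at primitive integral vectors, this is an anticanonical height on $Z(\QQ)$. For an open set $U\subseteq Z$ let $N_U(B)$ be the number of points of $U(\QQ)$ of height at most $B$.

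For a place $v$ of $\QQ$ let $\omega_v=|dx\,dy/dF|_v$ be the Leray measure on the set of zeros of $F$ over $\QQ_v$ with $x\neq0$ and $y\neq0$. Let $\sigma_p$ be the $\omega_p$-measure of the set of zeros with $x\in\ZZ_p^m$ and $y\in\ZZ_p^n$ both primitive. Finally let
\begin{equation}\label{eq:sigma}
\mathcal D:=\{(x,y):0\leq\log\|x\|\leq1,\ 0\leq\log\|y\|\leq1\},\qquad
\sigma_\infty:=\frac14\int_{\mathcal D}\frac{d\omega_\infty}{H}.
\end{equation}

\begin{thm}\label{thm:main}
For every nonempty Zariski open set $U\subseteq Z^\circ$ one has
\[
N_U(B)=(c_Z+o(1))\,B\log B,\qquad c_Z:=\frac{\sigma_\infty\prod_p\sigma_p}{(m-2)(n-2)},
\]
as $B\to\infty$. The constant $c_Z$ is the one predicted by Peyre, and it is positive if and only if $Z(\RR)\neq\emptyset$.
\end{thm}

This is the conjecture of Manin \cite{FMT} and Peyre \cite{Peyre} for $Z$. No hypothesis beyond smoothness is made on $F$.

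Schindler \cite{Schindler} adapted the method of Birch \cite{Birch} to biprojective hypersurfaces. In bidegree $(2,2)$ her theorem needs about two hundred variables in each factor. Browning and Hu \cite{BH} lowered this to $m=n>35$ by proving an asymptotic formula for the zeros of a quadratic form with an explicit dependence on the coefficients. To our knowledge theirs was the best result available. Systems of bidegree $(1,1)$ and $(2,1)$ are treated by Hochfilzer \cite{Hochfilzer}. In small dimension there are results for particular hypersurfaces, such as the asymptotic formula of \cite{BHB:bundle} and the upper bounds of \cite{BV}. The conjecture also makes a prediction, after removal of a thin set, when $\min(m,n)\leq12$. Our method does not reach those cases.

\subsection{The fibres}
For $x\in\ZZ^m$, $w\in C_c^\infty(\RR^n)$ and $Y\geq1$ let
\[
N_x(w,Y):=\sum_{\substack{y\in\ZZ^n\\F(x,y)=0}}w(y/Y).
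\]
With $e(t):=e^{2\pi it}$ put
\[
S_x(a,q):=q^{-n}\sum_{y\bmod q}e\Big(\frac{aF(x,y)}{q}\Big),\qquad
I_x(t):=\int_{\RR^n}w(y)e(tF(x,y))\,dy.
\]
The singular series and the singular integral of $F(x,\cdot)$ are
\[
\mathfrak S(x):=\sum_{q\geq1}\ \sideset{}{^*}\sum_{a\bmod q}S_x(a,q),\qquad
\mathfrak I(x):=\int_\RR I_x(t)\,dt,
\]
where the star means $(a,q)=1$. They converge absolutely when $M(x)$ has rank at least $5$. Theorem \ref{thm:main} is deduced from the following estimate.

\begin{thm}\label{thm:fibres}
For $1\leq X\leq Y$ one has
\[
\sum_x\big|N_x(w,Y)-\mathfrak S(x)\mathfrak I(x)Y^{n-2}\big|\ll_{F,w}X^{m-2}Y^{n-2-1/45},
\]
where $x$ runs over the primitive vectors with $X\leq|x|<2X$ and $\operatorname{rank}M(x)\geq13$.
\end{thm}

\noindent The form $F(x,\cdot)$ has coefficients of size $X^2$. Since the range extends down to $Y=X$, Theorem \ref{thm:fibres} and its analogue with $x$ and $y$ interchanged account for all points of $Z^\circ$.

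\subsection{Sketch of the proof of Theorem \ref{thm:fibres}}
The number $N_x(w,Y)$ is the integral over $\RR/\ZZ$ of the theta function
\begin{equation}\label{eq:theta}
\theta_x(\alpha):=\sum_{y\in\ZZ^n}w(y/Y)e(\alpha F(x,y)).
\end{equation}
Suppose that $m=n$ and $X=Y$. On the minor arcs we then have to save a little more than $X^4$ over the trivial bound, on average over $x$.

A typical $\alpha$ is within about $X^{-4}$ of a fraction $a/q$ with $q$ of size $X^2$. If $|\theta_x(\alpha)|$ is much larger than $Y^nP^{-n/2}$, then there are integral vectors $h\neq0$ and $c$ of size $O(P)$ with
\[
aM(x)h\equiv c\pmod q.
\]
In the classical argument one would now difference in $x$, which saves only $X^{n/6}$. We view the congruence instead as $n$ equations which determine $x$ from $(h,c)$. This allows $P=X^{1/2}$ and saves $X^{n/4}$. A moment estimate of Buterus, G\"otze, Hille and Margulis \cite{BGHM} shows that, for a typical $x$, values of $\theta_x$ of this size occur only on a set of measure about $X^{-1}$. The resulting condition is $n/4+1>4$.

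There are two obstacles. First, the map $x\mapsto M(x)h$ can have fibres of positive dimension. The smoothness of $Z$ implies that these are just rare enough. Second, we can count the solutions only to a squarefree modulus, so we have to replace $q$ by its radical. We therefore work with two consecutive approximations to $\alpha$. When their denominators have small radicals the bound for $\theta_x$ is weaker, but $\alpha$ is then confined to a small set.

The use of averages over the space of lattices to bound integrals of theta functions is due to G\"otze \cite{Gotze} and to \cite{BGHM}, which builds on the work of Eskin, Margulis and Mozes \cite{EMM}. Kim and Yeon \cite{KY} apply ideas of this kind to systems of quadratic forms.

The paper is arranged as follows. Notation and standard tools are collected in \S\ref{sec:prelim}. In \S\ref{sec:local} we measure how often a fibre is close to being degenerate. This is used in \S\ref{sec:near} to bound $\theta_x$ near fractions of moderate height. The congruence above is studied in \S\ref{sec:cong} and the moment estimate in \S\ref{sec:moment}. We combine these bounds in \S\ref{sec:minor} to prove Theorem \ref{thm:fibres}, and we deduce Theorem \ref{thm:main} in \S\ref{sec:proof}.

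\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
We write $|\cdot|$ for the Euclidean norm, and for the maximum norm over $\QQ_p$. Implied constants may depend on $F$, on the weights and on $\eps>0$, whose value may change from line to line. When a hypothesis is stated with $\ll$, the conclusion may depend on the constant implied there. The product of the primes dividing $q$ is $\rad(q)$.

Until \S\ref{sec:proof} we assume that $1\leq X\leq Y$. We also assume that $Y$ is large, since Theorem \ref{thm:fibres} is trivial for bounded $Y$.

\subsection{Restriction to thirteen variables}\label{ssec:restrict}
By Bertini's theorem, the restriction of $F$ to $\CC^m\times W$ defines a smooth hypersurface for all $W$ in a dense open subset of the Grassmannian of $13$-dimensional subspaces of $\CC^n$. If $x\in\CC^m$ and $M(x)$ has rank at least $13$, then $F(x,\cdot)$ is nondegenerate on a general $W$. Rational points are dense in the Grassmannian and the Zariski topology is noetherian. Hence there are finitely many rational subspaces $W$, each giving a smooth hypersurface, such that for every such $x$ the form $F(x,\cdot)$ is nondegenerate on one of them.

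Fix one of these subspaces. After a substitution in $\mathrm{GL}_n(\ZZ)$ it is spanned by the first $13$ coordinate vectors. Let $A(x)$ be the corresponding block of $M(x)$ and let $G(x,h):=\frac12h^tA(x)h$. Smoothness says that
\begin{equation}\label{eq:smooth}
x\neq0,\quad h\neq0,\quad A(x)h=0\qquad\Longrightarrow\qquad\nabla_xG(x,h)\neq0.
\end{equation}
This holds over every field of characteristic $0$ or $p>p_0$, where $p_0\geq2$ depends only on $F$.

It is enough to prove Theorem \ref{thm:fibres} with $x$ restricted to
\[
\mathcal X:=\{x\in\ZZ^m\text{ primitive}:X\leq|x|<2X,\ \det A(x)\neq0\}.
\]
We put $\EE f:=X^{-m}\sum_{x\in\mathcal X}f(x)$, and we write $\Pr(\cdot)$ for the value of $\EE$ on the indicator function of a condition.

For $x\in\mathcal X$ let $\delta_{13}\mid\delta_{12}\mid\dots\mid\delta_1$ be the elementary divisors of $A(x)$. Let $s_1\leq\dots\leq s_{13}\ll1$ be the absolute values of the eigenvalues of $X^{-2}A(x)$. Then
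\begin{equation}\label{eq:product}
\delta_j/s_j\gg1,\qquad\prod_{j=1}^{13}\delta_j/s_j=X^{26}.
\end{equation}

\subsection{Lattices and theta functions}
By Minkowski's second theorem, a lattice $\Delta\subset\RR^N$ satisfies
\begin{equation}\label{eq:count}
\#\{v\in\Delta:|v|\leq P\}\asymp_N\max_{\Delta'}\frac{P^{\operatorname{rank}\Delta'}}{\operatorname{covol}\Delta'}.
\end{equation}
Here $\Delta'$ runs over all subgroups of $\Delta$, and the zero subgroup has covolume $1$. We write $\hgt(\Delta)$ for the right hand side when $P=1$.

For a real symmetric $13\times13$ matrix $C$ and $P>0$ let
\[
\NN_P(C):=\#\{(h,k)\in\ZZ^{13}\times\ZZ^{13}:|h|\leq P,\ |Ch-k|\leq PY^{-2}\},
\]
and set
\[
\nu_x(\alpha):=Y^{-13}\NN_Y(\alpha A(x)).
\]
Thus $Y^{-13}\leq\nu_x(\alpha)\ll1$. Davenport's shrinking lemma \cite[Lemma 12.6]{Davenport} states that $\NN_Y(C)\ll(Y/P)^{13}\NN_P(C)$ for $0<P\leq Y$, uniformly in the symmetric matrix $C$. (By \eqref{eq:count} the choice of norm does not matter.) Hence
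\begin{equation}\label{eq:shrink}
\nu_x(\alpha)\ll P^{-13}\NN_P(\alpha A(x))\qquad(0<P\ll Y).
\end{equation}

\begin{lem}\label{lem:theta}
One has $\theta_x(\alpha)\ll Y^n\nu_x(\alpha)^{1/2}$.
\end{lem}

\begin{proof}
Fix the last $n-13$ coordinates of $y$ in \eqref{eq:theta}; there are $O(Y^{n-13})$ choices. Expand the squared modulus of the remaining sum, call the two variables $y'+h$ and $y'$, and apply Poisson summation in $y'$. The result is
\[
\ll Y^{13}\sum_{|h|\ll Y}\ \sum_{k\in\ZZ^{13}}\big(1+Y|\alpha A(x)h-k|\big)^{-30}.
\]
By \eqref{eq:count} this is $O(Y^{13}\NN_Y(\alpha A(x)))=O(Y^{26}\nu_x(\alpha))$.
\end{proof}

\subsection{Points in boxes}
The degree of an algebraic set is the sum of the degrees of its components.

\begin{lem}\label{lem:box}
Let $d=p_1\cdots p_k$ be squarefree. For each $i$ let $V_i\subseteq\overline{\FF}_{p_i}^{\,N}$ be an algebraic set of degree $O(1)$ and dimension at most $t_i$. Define
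\[
t(u):=\begin{cases}t_i&\text{if }p_1\cdots p_{i-1}\leq e^u<p_1\cdots p_i,\\N&\text{if }e^u\geq d.\end{cases}
\]
For $P\geq1$ the number of $z\in\ZZ^N$ with $|z|\ll P$ and $z\bmod p_i\in V_i$ for all $i$ is
\[
\ll_N d^\eps\exp\int_0^{\log P}t(u)\,du.
\]
\end{lem}

\begin{proof}
An algebraic set of dimension at most $t$ and degree $O(1)$ contains $O(K^t)$ points of a product of $N$ sets with at most $K$ elements each. This follows by slicing with coordinate hyperplanes; compare \cite[Lemma 4]{BHB:quartic}.

Let $i$ be maximal with $d':=p_1\cdots p_i\leq P$. There are $O(d^\eps p_1^{t_1}\cdots p_i^{t_i})$ admissible classes modulo $d'$. In each class write $z=z_0+d'z'$ with $|z'|\ll P/d'$. If $i=k$ there are $O((P/d')^N)$ choices of $z'$. If $i<k$ then $P/d'<p_{i+1}$, and the condition at $p_{i+1}$ leaves $O((P/d')^{t_{i+1}})$ choices.
\end{proof}

\subsection{Rational approximations}\label{ssec:approx}
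For $\alpha\in\RR$ define a norm on $\RR^2$ by
\[
|(q,a)|_\alpha:=|q|+X^2Y^2|q\alpha-a|.
\]
Let $R_1(\alpha)\leq R_2(\alpha)$ be the successive minima of $\ZZ^2$ for this norm. They are attained on a basis $(q_1,a_1),(q_2,a_2)$ with $q_1,q_2\geq0$, and
\begin{equation}\label{eq:minima}
R_1(\alpha)R_2(\alpha)\asymp X^2Y^2,\qquad R_1(\alpha)\ll XY.
\end{equation}
A nonzero integral vector of norm less than $X^2Y^2$ has $q\neq0$. In particular $q_1\geq1$. We normalize the measure on $\RR/\ZZ$ by
\[
d^*\alpha:=X^2Y^2\,d\alpha.
\]

\section{Local estimates}\label{sec:local}

The aim of this section is the following proposition, which we prove after two lemmas.

\begin{prop}\label{prop:local}
Let $1\leq r\leq13$. For $\sigma>0$ and $d\in\ZZ_{>0}$ one has
\[
\Pr(s_r\leq\sigma)\ll\max(\sigma,X^{-1})^r,\qquad
\Pr(d\mid\delta_r)\ll d^\eps\min(d,X^{1/2})^{-r}.
\]
\end{prop}

Let $k$ be $\RR$, $\CC$ or $\QQ_p$, and let $K\subset k^m-\{0\}$ be compact. For $\sigma\geq0$ let $K_r(\sigma)$ be the set of $x\in K$ for which there is an $r$-dimensional subspace $V\subseteq k^{13}$ with
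\begin{equation}\label{eq:nearkernel}
|A(x)h|\leq\sigma|h|\qquad(h\in V).
\end{equation}

\begin{lem}\label{lem:graph}
The set $K_r(\sigma)$ is a union of $O(1)$ subsets, on each of which
\begin{equation}\label{eq:graph}
|x-x'|\ll|\pi(x-x')|+\sigma
\end{equation}
for some projection $\pi$ onto $m-r$ of the coordinates. The implied constants depend on $k$ and $K$ but not on $\sigma$.
\end{lem}

\begin{proof}
Let $x_0\in K$ and let $V_0\subseteq\ker A(x_0)$ have dimension $r$. Let $B_0$ be a $13\times r$ matrix whose columns form a basis of $V_0$. By \eqref{eq:smooth} the quadratic forms $\partial_{x_i}G(x_0,\cdot)$ have no common nontrivial zero on $V_0\otimes\overline k$. Their restrictions to $V_0$ therefore span a space of dimension at least $r$. Equivalently, the linear map
\[
\Phi(t):=B_0^t\Big(\sum_it_i\,\partial_{x_i}A(x_0)\Big)B_0\qquad(t\in k^m)
\]
has rank at least $r$. Choose $\pi$ so that $|t|\ll|\pi(t)|+|\Phi(t)|$.

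Suppose that $(x,V)$ and $(x',V')$ satisfy \eqref{eq:nearkernel}, that $x,x'$ are within $\eta$ of $x_0$, and that $V,V'$ have basis matrices $B,B'$ within $\eta$ of $B_0$. Since $A(x')$ is symmetric,
\[
B'^t(A(x')-A(x))B=(A(x')B')^tB-B'^tA(x)B=O(\sigma).
\]
The left hand side is also $\Phi(x'-x)+O(\eta|x'-x|)$. This gives \eqref{eq:graph} if $\eta$ is small enough.

The pairs $(x_0,V_0)$ form a compact set, which is covered by finitely many of these open neighbourhoods. By compactness of $K$ and of the Grassmannian, the neighbourhoods contain all pairs satisfying \eqref{eq:nearkernel} once $\sigma$ is small. For $\sigma\gg1$ the lemma is trivial.
\end{proof}

\begin{cor}\label{cor:dim}
After increasing $p_0$, the following holds over algebraically closed fields of characteristic $0$ or $p>p_0$. The set of $x\neq0$ for which $A(x)$ has corank at least $r$ has dimension at most $m-r$, and
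\[
\dim\{(x,h):x\neq0,\ h\neq0,\ A(x)h=0\}\leq m.
\]
\end{cor}

\begin{proof}
Lemma \ref{lem:graph} with $k=\CC$ and $\sigma=0$ shows that the first set has Hausdorff dimension at most $2(m-r)$. This proves the first assertion over $\CC$, and it spreads out to almost all characteristics. The second follows on stratifying by the corank.
\end{proof}

Lemma \ref{lem:graph} is not uniform in $p$, so large primes need another argument. For $x\in\ZZ_p^m$ let $c_l(x)$ be the number of elementary divisors of $A(x)$ divisible by $p^l$. It depends only on $x$ modulo $p^l$.

\begin{lem}\label{lem:lift}
Let $p>p_0$, let $l\geq1$ and let $x\in\ZZ_p^m$ be primitive. Then
\[
\#\{t\bmod p:c_{l+1}(x+p^lt)\geq r\}\leq2^{13}p^{m-r}.
\]
\end{lem}

\begin{proof}
Put $c=c_l(x)$. Since $p$ is odd, a change of basis of $\ZZ_p^{13}$ brings $A(x)$ to the form $D\oplus p^lD'$, where $D$ is diagonal with entries of valuation less than $l$ and $D'$ is integral of size $c$. Let $V\subseteq\FF_p^{13}$ be the reduction of the second summand. It lies in the kernel of $A(x)$ modulo $p$.

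We have $A(x+p^lt)\equiv A(x)+p^l\sum_it_i\partial_{x_i}A(x)\pmod{p^{2l}}$. The first diagonal block of $A(x+p^lt)$ is $D$ times an element of $\mathrm{GL}_{13-c}(\ZZ_p)$, so its inverse has entries in $p^{1-l}\ZZ_p$. The off-diagonal blocks are divisible by $p^l$. They can thus be cleared by an integral change of basis, which changes the second diagonal block by a multiple of $p^{l+1}$. It follows that $c_{l+1}(x+p^lt)$ is the corank of the quadratic form
\[
g_t(h):=\tfrac12h^tD'h+t\cdot\nabla_xG(x,h)\qquad(h\in V).
\]

By \eqref{eq:smooth} the homogeneous quadratic map $h\mapsto\nabla_xG(x,h)$ has no nontrivial zero on $V\otimes\overline{\FF}_p$. Its fibres are therefore finite, and have at most $2^c$ points by B\'ezout's theorem. Evaluating the modulus of a Gauss sum and then summing over $t$ we obtain
\[
\sum_{t\bmod p}p^{\operatorname{corank}g_t}
=p^{-c}\sum_{t\bmod p}\Big|\sum_{h\in V}e\Big(\frac{g_t(h)}p\Big)\Big|^2
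\leq p^{m-c}\cdot2^cp^c.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Apply Lemma \ref{lem:graph} over $\RR$ to the points $x/X$. In each subset there are $O(X^{m-r})$ values of $\pi(x)$, and each leaves $O((1+\sigma X)^r)$ possibilities for $x$. This gives the first bound.

For $p>p_0$, Corollary \ref{cor:dim} and Lemma \ref{lem:lift} show that at most $(Cp^{m-r})^l$ primitive classes modulo $p^l$ have $c_l\geq r$, with $C$ independent of $p$ and $l$. For the finitely many primes with $p\leq p_0$ or $p^\eps<C$, Lemma \ref{lem:graph} with $\sigma=p^{-l}$ gives the bound $O_p(p^{l(m-r)})$. Hence the condition $d\mid\delta_r$ confines $x$ to $O(d^{m-r+\eps})$ classes modulo $d$. This proves the second bound when $d\leq X$.

If $d>X$ then $d$ has either a divisor in $[X^{1/2},X]$ or a prime factor $p>X$. In the first case we use that divisor. In the second we may suppose that $X>p_0$, and Corollary \ref{cor:dim} and Lemma \ref{lem:box} give $\Pr(p\mid\delta_r)\ll d^\eps X^{-r}$.
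\end{proof}

\section{Theta functions near rational points}\label{sec:near}

Let $\alpha=a/q+z$ with $q\geq1$ and $(a,q)=1$. Put
\[
\tau:=X^2Y^2|z|,\qquad R:=q(1+\tau)=|(q,a)|_\alpha.
\]
For $x\in\mathcal X$ and $T>0$ define
\[
\rho_j:=\frac{q}{(q,\delta_j)}(1+\tau s_j),\qquad
\Psi_T(x):=\prod_{j=1}^{13}\min(T,\rho_j)^{-1/2}.
\]
We have
\begin{equation}\label{eq:rho}
1\leq\rho_1\leq\dots\leq\rho_{13},\qquad\rho_j\gg\frac{Rs_j}{(q,\delta_j)}.
\end{equation}

\begin{lem}\label{lem:pointwise}
For every $T>0$ one has $S_x(a,q)I_x(zY^2)\ll\Psi_T(x)$. If $T\ll\min(Y,Y^2/R)$ then also $\nu_x(\alpha)^{1/2}\ll\Psi_T(x)$.
\end{lem}

\begin{proof}
Differencing in the first $13$ variables as in Lemma \ref{lem:theta} gives
\begin{align*}
|S_x(a,q)|^2&\leq q^{-13}\#\{h\bmod q:A(x)h\equiv0\}=\prod_j\frac{(q,\delta_j)}q,\\
|I_x(zY^2)|^2&\ll\int_{|h|\ll1}\big(1+\tau X^{-2}|A(x)h|\big)^{-30}dh\ll\prod_j(1+\tau s_j)^{-1}.
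\end{align*}
This proves the first assertion.

For the second let $P$ be a small constant multiple of $T$. If $(h,k)$ is counted by $\NN_P(\alpha A(x))$ then
\begin{equation}\label{eq:c}
|aA(x)h-qk|\leq|q\alpha-a|\,|A(x)h|+q\,|\alpha A(x)h-k|\ll PY^{-2}|(q,a)|_\alpha.
\end{equation}
By the choice of $P$ this forces $aA(x)h=qk$. So $h$ determines $k$, lies in the lattice
\[
\Gamma:=\{h\in\ZZ^{13}:A(x)h\equiv0\bmod q\},
\]
and satisfies $|zA(x)h|\leq PY^{-2}$. In particular $|Jh|\ll P$, where $J:=(1+\tau^2X^{-4}A(x)^2)^{1/2}$.

The elementary divisors of $\Gamma$ in $\ZZ^{13}$ are the numbers $q/(q,\delta_j)$. Hence the exterior product of $r$ independent vectors of $\Gamma$ is a nonzero integral vector divisible by $\prod_{j\leq r}q/(q,\delta_j)$. Applying $J$ multiplies its length by $\gg\prod_{j\leq r}(1+\tau s_j)$. Every subgroup of rank $r$ of $J\Gamma$ therefore has covolume $\gg\rho_1\cdots\rho_r$. By \eqref{eq:count} we get $\NN_P(\alpha A(x))\ll\prod_j\max(1,P/\rho_j)$, and \eqref{eq:shrink} completes the proof.
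\end{proof}

\begin{lem}\label{lem:Psi}
\begin{enumerate}
\item If $1\ll T\ll\min(R^{1/2},X)$ then $\EE\Psi_T\ll R^\eps T^{-13/2}$.
\item If $T=\max(R^{1/3},RX^{-2})$ then $\EE\Psi_T\ll R^{-13/6+\eps}$.
\end{enumerate}
\end{lem}

\begin{proof}
We sort the $x$ by the number $r$ of indices with $\rho_j<T$. If $r\geq1$ then \eqref{eq:rho} shows that $(q,\delta_r)\gg(R/T)^{1/2}$ or $s_r\ll(T/R)^{1/2}$. By Proposition \ref{prop:local} and the divisor bound, the proportion of $x$ with a given $r$ is
\[
\ll R^\eps\min(R/T,X)^{-r/2}.
\]
By \eqref{eq:product} and \eqref{eq:rho}, these $x$ satisfy
\[
\Psi_T(x)\ll T^{(r-13)/2}\min(1,X^{13}R^{-r/2}).
\]
Part (1) follows, since there $T\ll\min(R/T,X)$. For $R\leq X^3$ part (2) is a special case of part (1).

If $R>X^3$ then $T=RX^{-2}>X$. Up to the factor $R^\eps$, the contribution of a given $r$ is
\[
\ll T^{-13/2}\min\big((T/X)^{r/2},X^{13-3r/2}\big).
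\]
Use the first term for $r\leq8$ and the second for $r\geq9$. In both cases we obtain at most $T^{-5/2}X^{-4}=R^{-2}T^{-1/2}\leq R^{-13/6}$.
\end{proof}

In particular
\begin{equation}\label{eq:mainterm}
\EE|S_x(a,q)I_x(zY^2)|\ll\big(q(1+\tau)\big)^{-13/6+\eps}.
\end{equation}

\section{Congruences to squarefree moduli}\label{sec:cong}

The bounds of \S\ref{sec:near} become trivial as $R$ approaches $Y^2$. The next proposition replaces them in that range.

\begin{prop}\label{prop:cong}
Let $q\geq1$, let $d$ be a squarefree divisor of $q$, and put $Q:=\min(d,X)$. Let $1\leq R\ll Y^4$ and $P\geq1$ satisfy
\begin{equation}\label{eq:PQ}
P(1+PRY^{-2})\ll Q.
\end{equation}
\begin{enumerate}
\item If $(a,d)=1$ and $|(q,a)|_\alpha\ll R$ then $\EE\nu_x(\alpha)\ll Y^\eps P^{-13}$.
\item If $q(1+X^2Y^2|z|)\ll R$ then
\[
\sideset{}{^*}\sum_{a\bmod q}\EE\Big(\NN_P\big((a/q+z)A(x)\big)-1\Big)\ll Y^\eps\Big(Q+\frac{qP}Q\Big).
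\]
\end{enumerate}
\end{prop}

\noindent The conclusion of (1) is trivially true for $0<P<1$. The proof rests on the following count.

\begin{lem}\label{lem:cong}
Let $d$ be squarefree, let $Q:=\min(d,X)$, and let $P,E\geq1$ satisfy $PE\ll Q$. Consider the triples $(x,h,c)\in\mathcal X\times\ZZ^{13}\times\ZZ^{13}$ with $0<|h|\leq P$ and $|c|\leq E$.
\begin{enumerate}
\item For a given $b$ coprime to $d$, the number of triples with $bA(x)h\equiv c\pmod d$ is $O(d^\eps X^mPE/Q)$.
\item The number of triples for which this congruence holds with some $b$ coprime to $d$ is $O(d^\eps X^mPE)$.
\end{enumerate}
\end{lem}

\begin{proof}
Discarding the primes $p\leq p_0$ changes $Q$ by a bounded factor, so we assume that none of them divides $d$. We may also restrict to vectors $h$ which are nonzero modulo every $p\mid d$. Indeed, if $f$ is the greatest common divisor of $d$ and the entries of $h$, we replace $(h,P,d,b)$ by $(h/f,P/f,d/f,bf)$. This does not increase $PE$ or $PE/Q$, and there are $O(d^\eps)$ values of $f$. In case (2) we put $b=1$ in the following definition.

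For $p\mid d$ let
\[
Z_p(h,c):=\{\xi\in\overline{\FF}_p^{\,m}:bA(\xi)h=c\}.
\]
In case (1) the reduction of $x$ lies in $Z_p(h,c)$. In case (2) it lies in the cone over $Z_p(h,c)$, because $A$ is homogeneous. So this set is nonempty for the triples being counted. Write its dimension as $m-\kappa_p$.

We claim that, for a given value $\kappa$ of $\kappa_p$,
\begin{itemize}
\item[(a)] $h$ lies in a fixed algebraic set of dimension at most $\kappa$ modulo $p$;
\item[(b)] given $h$, the vector $c$ lies in an algebraic set of dimension at most $\kappa$ modulo $p$.
\end{itemize}
Claim (b) is the theorem on the dimension of fibres, applied to $\xi\mapsto bA(\xi)h$. Claim (a) is clear for $\kappa=m$, since $m\geq13$. Suppose that $\kappa<m$. The points at infinity of $Z_p(h,c)$ satisfy $A(\xi)h=0$, so $Z_p(h,0)$ has dimension at least $m-\kappa\geq1$. By Corollary \ref{cor:dim}, the vectors $h\neq0$ with this property form a set of dimension at most $\kappa$. This proves (a). The set is stable under scaling, so we also see that $\kappa\geq1$. All the sets used here belong to fixed constructible families over $\ZZ$, and hence their closures have degree $O(1)$.

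There are $O(d^\eps)$ choices for $(\kappa_p)_{p\mid d}$. Fix one, and order the primes so that $\kappa_p$ is nondecreasing. Let $\kappa(u)$ be the step function built from these values as in Lemma \ref{lem:box}, with $\kappa(u):=m$ for $e^u\geq d$. Put
\[
\phi(T):=\exp\int_0^{\log T}\kappa(u)\,du.
\]
By Lemma \ref{lem:box}, and up to factors $O(d^\eps)$, there are at most $\phi(P)$ choices of $h$, then $\phi(E)$ choices of $c$, and then $X^m/\phi(Q)$ choices of $x$ in case (1). In case (2) the dimensions for $x$ go up by at most one, which costs a factor $Q$.

Since $\kappa(u)$ is nondecreasing we have $\phi(P)\phi(E)\leq\phi(PE)$. Since $1\leq\kappa(u)\leq m$ and $PE\ll Q$ we have $\phi(PE)/\phi(Q)\ll PE/Q$. Both bounds follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cong}]
Note that $P\ll X\leq Y$. A nonzero pair $(h,k)$ counted by $\NN_P(\alpha A(x))$ has $h\neq0$, and it is determined by $h$ and $c:=aA(x)h-qk$. The computation in \eqref{eq:c} gives $|c|\leq E$ for some $E\geq1$ with $E\asymp1+PRY^{-2}$. Moreover
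\begin{equation}\label{eq:congq}
aA(x)h\equiv c\pmod q.
\end{equation}
Lemma \ref{lem:cong}(1) now gives $\EE\NN_P(\alpha A(x))\ll Y^\eps$. With \eqref{eq:shrink} this proves (1).

For (2) consider first the pairs with $c=0$. By Lemma \ref{lem:cong}(1) with $E=1$ they contribute $O(Y^\eps P/Q)$ for each $a$.

If $c\neq0$, let $g\leq E$ be the greatest common divisor of $q$ and the entries of $c$. For given $(x,h,c)$, at most $g$ invertible classes $a$ satisfy \eqref{eq:congq}. Put $d':=d/(d,g)$. Then $g$ is invertible modulo $d'$, and $PE/g\ll\min(d',X)$. We apply Lemma \ref{lem:cong}(2) to the triples $(x,h,c/g)$ with modulus $d'$. The contribution of a given $g$ is thus
\[
\ll Y^\eps g\cdot PE/g\ll Y^\eps Q,
\]
and we sum over $g\mid q$.
\end{proof}

\section{A moment of the theta function}\label{sec:moment}

Let $\mathrm{SL}_2(\RR)$ act on $\RR^{26}=\RR^{13}\oplus\RR^{13}$ by scalar blocks. We use the following case of the mean value theorem of Buterus, G\"otze, Hille and Margulis \cite[\S5]{BGHM}, where $\hgt$ is denoted by $\alpha$.

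\begin{thm}[\cite{BGHM}]\label{thm:BGHM}
Let $2/13<\beta\leq1/2$. For every lattice $\Delta\subset\RR^{26}$ of covolume $1$ and every $g\in\mathrm{SL}_2(\RR)$ one has
\[
\int_{\mathrm{SO}_2(\RR)}\hgt(gk\Delta)^\beta\,dk\ll_\beta\hgt(\Delta)^\beta\,\|g\|^{13\beta-2},
\]
where $\|g\|$ is the operator norm.
\end{thm}

\begin{prop}\label{prop:moment}
One has $\int_0^1\EE\big(\nu_x(\alpha)^{2/13}\big)\,d^*\alpha\ll XY^{1+\eps}$.
\end{prop}

\begin{proof}
Let $C_0$ and $C$ be real symmetric matrices, with $C$ invertible and of norm $O(1)$. We first show that
\begin{equation}\label{eq:window}
\int_0^1\big(Y^{-13}\NN_Y(C_0+tC)\big)^\beta\,dt\ll_\beta Y^{-2}|\det C|^{-\beta}\qquad(2/13<\beta\leq1/2).
\end{equation}
Let $\Delta_0:=\{(h,C_0h-k):h,k\in\ZZ^{13}\}$. It has covolume $1$ and no nonzero vector of length less than $1$, so $\hgt(\Delta_0)\ll1$. Put $C_+:=(C^2)^{1/2}$ and
\begin{gather*}
g_Y(h,v):=(Y^{-1}h,Yv),\qquad u_t(h,v):=(h,v+th),\\
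D(h,v):=(C_+^{-1/2}Ch,\ C_+^{-1/2}v).
\end{gather*}
Then $|\det D|=1$, the maps $D$ and $g_Y$ commute, and $D^{-1}u_tD(h,v)=(h,v+tCh)$. Each of $D^{\pm1}$ multiplies $\hgt$ by $O(|\det C|^{-1/2})$. Therefore
\[
\NN_Y(C_0+tC)\asymp\hgt(D^{-1}g_Yu_tD\Delta_0)\ll|\det C|^{-1/2}\hgt(g_Yu_tD\Delta_0).
\]
For $0\leq t\leq1$ write $u_t=b_tk_t$, where $b_t$ is upper triangular and $k_t$ is the rotation by $\arctan t$. The matrices $g_Yb_tg_Y^{-1}$ and their inverses are bounded, so we may replace $u_t$ by $k_t$. Now \eqref{eq:window} follows from Theorem \ref{thm:BGHM} with $\Delta=D\Delta_0$.

Cover $[0,1]$ by $O(X^2)$ intervals of length $X^{-2}$. On each of them $\alpha A(x)=C_0+tX^{-2}A(x)$ with $0\leq t\leq1$. Let $C$ be obtained from $X^{-2}A(x)$ by replacing the eigenvalues of absolute value less than $Y^{-2}$ by $Y^{-2}$. By \eqref{eq:count} this changes $\NN_Y$ by a bounded factor. Apply \eqref{eq:window} with $\beta=2/13+\eps$ and recall that $\nu_x\geq Y^{-13}$. We obtain
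\[
\int_0^1\nu_x(\alpha)^{2/13}\,d^*\alpha\ll X^2Y^\eps\,\Omega(x),\qquad
\Omega(x):=\prod_j\max(s_j,Y^{-2})^{-2/13}.
\]
It remains to show that $\EE\Omega\ll Y/X$.

Put $\tilde s_j:=\max(s_j,X^{-1})$. By Proposition \ref{prop:local} we have $\EE\tilde s_j^{\,-t}\ll_t1$ for $0<t<j$. Let $\gamma:=\sum_{j\leq13}1/j$, so that $\gamma<13/4$. H\"older's inequality with the exponents $j\gamma$ gives
\[
\EE\prod_j\tilde s_j^{\,-4/13}\ll1.
\]
Let $r$ be the number of indices with $s_j<X^{-1}$. Then $\Omega(x)\leq(Y^2/X)^{2r/13}\prod_j\tilde s_j^{\,-2/13}$. By the Cauchy--Schwarz inequality and Proposition \ref{prop:local}, a given $r\leq3$ contributes
\[
\ll(Y^2/X)^{2r/13}X^{-r/2}\leq(Y/X)^{12/13}.
\]
Finally $\Omega(x)\leq X^4$, because $|\det A(x)|\geq1$. Since $\Pr(r\geq4)\ll X^{-4}$, the remaining $x$ contribute $O(1)$.
\end{proof}

\section{Integrals over the minor arcs}\label{sec:minor}

Let $\mathfrak m:=\{\alpha\in\RR/\ZZ:R_1(\alpha)>Y^{1/2}\}$. In this section we prove the following bound and then deduce Theorem \ref{thm:fibres}.

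\begin{thm}\label{thm:minor}
One has $\int_{\mathfrak m}\EE\big(\nu_x(\alpha)^{1/2}\big)\,d^*\alpha\ll Y^{-1/44+\eps}$.
\end{thm}

Let $\mathfrak m(R)$ be the set of $\alpha$ with $R<R_1(\alpha)\leq2R$. By \eqref{eq:minima}, $\mathfrak m$ is covered by $O(\log Y)$ such sets with $Y^{1/2}\leq R\ll XY$. We use the basis $(q_1,a_1),(q_2,a_2)$ of \S\ref{ssec:approx}. On $\mathfrak m(R)$ we have $q_1\leq2R$, and the points with a given $q_1$ form a set of $d^*\alpha$-measure $O(R)$. The integral of $\EE(\nu_x^{1/2})\,d^*\alpha$ over a set will be called its \emph{contribution}.

\begin{prop}\label{prop:A}
If $R\leq Y^{3/2}$ then the contribution of $\mathfrak m(R)$ is $O(R^{-1/6+\eps})$.
\end{prop}

\begin{proof}
The number $T=\max(R^{1/3},RX^{-2})$ satisfies $T\ll\min(Y,Y^2/R)$, because $R\leq Y^{3/2}$ and $R\ll XY$. By Lemmas \ref{lem:pointwise} and \ref{lem:Psi}(2) the integrand is $O(R^{-13/6+\eps})$. The measure of $\mathfrak m(R)$ is $O(R^2)$.
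\end{proof}

Suppose from now on that $R>Y^{3/2}$, and put $L:=Y^2/R$ and $\Lambda:=Y/X$. Since $R\ll XY$ we have
\begin{equation}\label{eq:L}
Y\ll X^2,\qquad1\leq\Lambda\ll L\leq Y^{1/2}\ll X,\qquad R=X^2\Lambda^2/L\ll X^2L.
\end{equation}

\begin{prop}\label{prop:B}
The part of $\mathfrak m(R)$ on which $\rad(q_1)\geq X$ has contribution $O(X^{-1/22+\eps})$.
\end{prop}

\begin{proof}
Take $P:=(XL)^{1/2}$. By \eqref{eq:L}, condition \eqref{eq:PQ} holds with $Q=X$. Let $\chi_x(\alpha)$ be $1$ if $\NN_P(\alpha A(x))>1$ and $0$ otherwise.

If $\chi_x(\alpha)=0$ then $\nu_x(\alpha)\ll P^{-13}$ by \eqref{eq:shrink}, so $\nu_x^{1/2}\ll P^{-9/2}\nu_x^{2/13}$. By Proposition \ref{prop:moment} these pairs $(x,\alpha)$ contribute
\[
\ll X^{2+\eps}\Lambda(XL)^{-9/4}\ll X^{-1/4+\eps}.
\]

For the other pairs we use $\chi_x\nu_x\ll P^{-13}(\NN_P(\alpha A(x))-1)$. Apply Proposition \ref{prop:cong}(2) with $q=q_1$ and $d=\rad(q)$. The variable $z$ runs over an interval of $d^*\alpha$-measure $O(R/q)$. Hence, on the set under consideration,
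\[
\int\EE(\chi_x\nu_x)\,d^*\alpha\ll X^\eps P^{-13}\sum_{q\leq2R}\frac Rq\Big(X+\frac{qP}X\Big)
\ll X^\eps P^{-13}\Big(RX+\frac{R^2P}X\Big).
\]
By \eqref{eq:L} this is $O(X^{-3+\eps}L^{-4})$. As $\frac12=\frac{13}{22}\cdot\frac2{13}+\frac9{22}$, H\"older's inequality and Proposition \ref{prop:moment} give
\[
\int\EE(\chi_x\nu_x^{1/2})\,d^*\alpha\ll X^\eps(X^2\Lambda)^{13/22}(X^{-3}L^{-4})^{9/22}\ll X^{-1/22+\eps}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:C}
The part of $\mathfrak m(R)$ on which $\rad(q_1)<X$ has contribution $O(X^{-1/8+\eps})$.
\end{prop}

\begin{proof}
By \eqref{eq:minima} we have $R_2(\alpha)\asymp X^2L$, and so $q_2\geq1$. Split the set into $O(\log^2Y)$ pieces on which $Q_i\leq\rad(q_i)<2Q_i$ for $i=1,2$, where $1\leq Q_1<X$ and $Q_2\geq1$. Fix a piece and define
\[
P_1^2:=Q_1L,\qquad P_2^2:=\min(Q_2,X)\min(1,\Lambda^2/L),\qquad P_3:=X^{1/4}.
\]
We claim that on this piece
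\begin{equation}\label{eq:three}
\EE\big(\nu_x(\alpha)^{1/2}\big)\ll X^\eps P_i^{-13/2}\qquad(i=1,2,3).
\end{equation}

Let $i=1$. If $Q_1\geq L$ then $P_1(1+P_1/L)\ll Q_1$. We then apply Proposition \ref{prop:cong}(1) to $(q_1,a_1)$ with $d=\rad(q_1)$, and use the Cauchy--Schwarz inequality. If $Q_1<L$ we use Lemmas \ref{lem:pointwise} and \ref{lem:Psi}(1) with $T=L\geq P_1$. Their hypotheses hold by \eqref{eq:L}.

For $i=2$ we apply Proposition \ref{prop:cong}(1) to $(q_2,a_2)$ with $d=\rad(q_2)$. Since $R_2(\alpha)Y^{-2}\asymp L/\Lambda^2$, condition \eqref{eq:PQ} holds whenever $P_2\geq1$.

For $i=3$ choose a prime $\ell\in[CX,2CX]$, where $C$ is a large constant. By Minkowski's theorem there is a nonzero $(q,a)\in\ZZ^2$ with $\ell\mid q$ and $|(q,a)|_\alpha\ll XY\ell^{1/2}$, the constant being absolute. Here $q\neq0$, and we may take $q>0$. If $\ell$ divided $a$ we would have
\[
R_1(\alpha)\ll XY\ell^{-1/2}\leq C^{-1/2}Y^{3/2},
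\]
which is false for large $C$. So Proposition \ref{prop:cong}(1) applies with $d=\ell$, and \eqref{eq:PQ} holds for $P_3$ because $|(q,a)|_\alpha Y^{-2}\ll X^{1/2}$. This proves \eqref{eq:three}.

Let $P:=\max(P_1,P_2,P_3)$. We show that the piece has measure $O(X^\eps P^6)$. Its contribution is then $O(X^\eps P^{-1/2})=O(X^{-1/8+\eps})$, as required. Recall that only $O(Y^\eps)$ positive integers up to $Y^4$ have a given radical. Thus $q_i$ takes $O(X^\eps Q_i)$ values.

Suppose that $Q_2\geq X$. The measure is $O(X^\eps Q_1R)$, and by \eqref{eq:L}
\[
\frac{P_1^2P_2^4}{Q_1R}=\min\Big(\frac{L^2}{\Lambda^2},\Lambda^2\Big)\gg1.
\]

Suppose that $Q_2<X$. The relation $q_1a_2-q_2a_1=\pm1$ shows that $(q_1,q_2)$ leaves at most two choices for $a_i$ modulo $q_i$. It also gives
\[
X^2Y^2\leq q_1R_2(\alpha)+q_2R_1(\alpha).
\]
By \eqref{eq:minima} it follows that $q_i\gg R_i(\alpha)$ for some $i$, and then $|\alpha-a_i/q_i|\ll X^{-2}Y^{-2}$. Each pair $(q_1,q_2)$ therefore accounts for a set of measure $O(1)$. The total measure is $O(X^\eps Q_1Q_2)$, and $Q_1Q_2\ll P_1^2P_2^2\leq P^6$.
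\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minor}]
Proposition \ref{prop:A} gives $O(Y^{-1/12+\eps})$ for $R\leq Y^{3/2}$. For larger $R$ we have $X\gg Y^{1/2}$, and we use Propositions \ref{prop:B} and \ref{prop:C}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibres}]
We have $N_x(w,Y)=\int_0^1\theta_x(\alpha)\,d\alpha$. By Lemma \ref{lem:theta} and Theorem \ref{thm:minor},
\[
\sum_{x\in\mathcal X}\int_{\mathfrak m}|\theta_x(\alpha)|\,d\alpha\ll X^{m-2}Y^{n-2-1/44+\eps}.
\]
The complement of $\mathfrak m$ is the union of the arcs $\alpha=a/q+z$ with $(a,q)=1$ and $q(1+\tau)\leq Y^{1/2}$, where $\tau=X^2Y^2|z|$. They are disjoint by \eqref{eq:minima}.

On such an arc split $y$ into classes modulo $q$ and apply Poisson summation. The frequency $k\in\ZZ^n$ contributes at most
\[
Y^n\Big|\int_{\RR^n}w(y)e\big(zY^2F(x,y)-Yk\cdot y/q\big)\,dy\Big|.
\]
The derivatives of $zY^2F(x,y)$ are $O(\tau)$ on the support of $w$. For $k\neq0$, integration by parts therefore bounds the integral by $O_N((Y^{1/2}|k|)^{-N})$ for every $N$. Hence
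\[
\theta_x(a/q+z)=Y^nS_x(a,q)I_x(zY^2)+O(1).
\]
If we sum the main term over all $a/q$ modulo $1$ and integrate over all $z\in\RR$, we get $\mathfrak S(x)\mathfrak I(x)Y^{n-2}$. The triples $(q,a,z)$ with $q(1+\tau)\leq2R$ have total $d^*\alpha$-measure $O(R^2)$. So by \eqref{eq:mainterm}, the terms with $q(1+\tau)>Y^{1/2}$ contribute $O(X^{m-2}Y^{n-2-1/12+\eps})$ after summation over $\mathcal X$. Adding the bounds for the finitely many subspaces of \S\ref{ssec:restrict} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We now allow arbitrary $X,Y>0$. Define a measure on $(\RR^m-\{0\})\times(\RR^n-\{0\})$ by
\[
\lambda_{X,Y}(f):=X^{2-m}Y^{2-n}\sum_{(x,y)}f(x/X,y/Y),
\]
where the sum is over the pairs of primitive vectors representing points of $U(\QQ)$. Convergence of measures will mean convergence on continuous functions of compact support.

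\begin{prop}\label{prop:limit}
The measures $\lambda_{X,Y}$ are bounded on each compact set, uniformly in $X$ and $Y$. The product $\prod_p\sigma_p$ converges absolutely, and
\[
\lambda_{X,Y}\longrightarrow\Big(\prod_p\sigma_p\Big)\omega_\infty
\]
as $X$, $Y$ and $|\log(Y/X)|$ all tend to infinity.
\end{prop}

\begin{proof}
By homogeneity,
\begin{equation}\label{eq:SI}
\mathfrak S(x)\mathfrak I(x)=X^{-2}\sum_{q\geq1}\ \sideset{}{^*}\sum_{a\bmod q}\int_\RR S_x(a,q)I_{x/X}(t)\,dt.
\end{equation}
By \eqref{eq:mainterm}, the absolute value of the integrand is $O((q(1+|t|))^{-13/6+\eps})$ on average over the $x$ in Theorem \ref{thm:fibres}. This majorant is summable and integrable, and does not depend on $X$.

Theorem \ref{thm:fibres} now shows that for $1\leq X\leq Y$ there are $O(X^{m-2}Y^{n-2})$ points of $Z^\circ(\QQ)$ with $X\leq|x|<2X$ and $Y\leq|y|<2Y$. Our hypotheses are symmetric in $x$ and $y$, so this also holds for $1\leq Y\leq X$. The first assertion follows.

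For the limit we may assume by symmetry that $Y/X\to\infty$. Define $\lambda'_{X,Y}$ like $\lambda_{X,Y}$, but without requiring $y$ to be primitive. Define $\lambda''_{X,Y}$ by summing over all zeros of $F$ with $x$ primitive, $\operatorname{rank}M(x)\geq13$ and $y\neq0$.

Let $f(x,y)=v(x)w(y)$, with $v$ and $w$ smooth and compactly supported away from $0$. By Theorem \ref{thm:fibres},
\[
\lambda''_{X,Y}(f)=X^{2-m}\sum_xv(x/X)\mathfrak S(x)\mathfrak I(x)+o(1).
\]
Insert \eqref{eq:SI}. By dominated convergence we may pass to the limit for each $(q,a,t)$ separately. The vectors with $\operatorname{rank}M(x)<13$ have density zero, and primitive vectors are equidistributed in the set $\mathcal P$ of primitive elements of $\widehat{\ZZ}^m$. The limit is therefore the product of
\[
\sum_{q\geq1}\ \sideset{}{^*}\sum_{a\bmod q}\int_{\mathcal P\times\widehat{\ZZ}^n}e\Big(\frac{aF(x,y)}q\Big)dx\,dy
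\quad\text{and}\quad
\int_\RR\int_{\RR^{m+n}}f(x,y)e(tF(x,y))\,dx\,dy\,dt.
\]
The second factor is $\omega_\infty(f)$ by Fourier inversion, since $F$ is a submersion on the support of $f$. The first converges absolutely by the same majorant. It is an Euler product whose factor at $p$ is
\[
\lim_{l\to\infty}p^l\operatorname{vol}\{(x,y)\in\ZZ_p^{m+n}:x\text{ primitive},\ p^l\mid F(x,y)\}=\frac{\sigma_p}{1-p^{2-n}},
\]
as one sees by sorting $y$ according to its valuation. Hence $\lambda''_{X,Y}\to\zeta(n-2)(\prod_p\sigma_p)\omega_\infty$.

The difference $\lambda''_{X,Y}-\lambda'_{X,Y}$ is the restriction of $\lambda''_{X,Y}$ to the cone over $Z-U$. This is a closed set of $\omega_\infty$-measure zero, because $Z$ is smooth and irreducible. So $\lambda'_{X,Y}$ has the same limit. Finally
\[
\lambda'_{X,Y}=\sum_{k\geq1}k^{2-n}\lambda_{X,Y/k},\qquad
\lambda_{X,Y}=\sum_{k\geq1}\mu(k)k^{2-n}\lambda'_{X,Y/k}.
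\]
The first identity shows that the $\lambda'_{X,Y}$ are uniformly bounded on compact sets. We may therefore pass to the limit term by term in the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For nonzero $x$ and $y$, the set of $(X,Y)$ with $(x/X,y/Y)\in\mathcal D$ has measure $1$ for $dX\,dY/(XY)$. Each rational point has four primitive representatives. Put $t:=X^{m-2}Y^{n-2}/B$ and $\mathcal D_t:=\mathcal D\cap\{H\leq1/t\}$, which is empty for $t>1$. With $u:=\log X/\log B$ we obtain
\[
4N_U(B)=\int_0^\infty\!\!\int_0^\infty Bt\,\lambda_{X,Y}(\mathcal D_t)\,\frac{dX\,dY}{XY}
=\frac{B\log B}{n-2}\int_0^1\!\int_\RR\lambda_{X,Y}(\mathcal D_t)\,du\,dt.
\]
The last integrand is bounded. It vanishes unless $X,Y\geq e^{-1}$, and so unless $u$ is within $O(1/\log B)$ of $[0,1/(m-2)]$. By homogeneity the boundary of $\mathcal D_t$ is $\omega_\infty$-null. Proposition \ref{prop:limit} applies for each fixed $t$ and each fixed $u\in(0,1/(m-2))$ other than $1/(m+n-4)$. By dominated convergence,
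\[
\frac{4N_U(B)}{B\log B}\longrightarrow\frac{\prod_p\sigma_p}{(m-2)(n-2)}\int_0^1\omega_\infty(\mathcal D_t)\,dt
=\frac{\prod_p\sigma_p}{(m-2)(n-2)}\int_{\mathcal D}\frac{d\omega_\infty}H.
\]
By \eqref{eq:sigma} this is $4c_Z$.

It remains to compare $c_Z$ with the prediction in \cite{Peyre}. By the Lefschetz theorem the geometric Picard group of $Z$ is freely generated by $\mathcal O(1,0)$ and $\mathcal O(0,1)$, with trivial Galois action. These classes are effective and not big, so they span the effective cone. The anticanonical class is $\mathcal O(m-2,n-2)$. Peyre's cone constant is thus $1/((m-2)(n-2))$, the cohomological factor is $1$, and the convergence factors are $(1-p^{-1})^2$.

The Tamagawa measure on $Z(\QQ_v)$ is obtained by dividing $\omega_v$ by the local height and taking the quotient by the action of $(\QQ_v^\times)^2$, each factor carrying the measure $dt/|t|_v$. Its total mass is $\sigma_\infty$ at the real place and $(1-p^{-1})^{-2}\sigma_p$ at $p$. Hence $c_Z$ is Peyre's constant.

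Every quadratic form in at least five variables over $\QQ_p$ is isotropic, so $Z(\QQ_p)\neq\emptyset$ and $\sigma_p>0$ for all $p$. Since the product converges absolutely, $c_Z>0$ exactly when $\sigma_\infty>0$, that is, when $Z(\RR)\neq\emptyset$.
\end{proof}

\begin{thebibliography}{BGHM22}

\bibitem[Bir62]{Birch}
B.~J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.

\bibitem[BHB09]{BHB:quartic}
T.~D. Browning and D.~R. Heath-Brown, \emph{Rational points on quartic hypersurfaces}, J. Reine Angew. Math. \textbf{629} (2009), 37--88.

\bibitem[BHB20]{BHB:bundle}
T.~D. Browning and D.~R. Heath-Brown, \emph{Density of rational points on a quadric bundle in $\PP^3\times\PP^3$}, Duke Math. J. \textbf{169} (2020), 3099--3165.

\bibitem[BH19]{BH}
T.~D. Browning and L.~Q. Hu, \emph{Counting rational points on biquadratic hypersurfaces}, Adv. Math. \textbf{349} (2019), 920--940.

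\bibitem[BV26]{BV}
T.~Browning and M.~Verzobio, \emph{Towards linear growth for biprojective hypersurfaces of small dimension}, arXiv:2610.13163.

\bibitem[BGHM22]{BGHM}
P.~Buterus, F.~G\"otze, T.~Hille and G.~Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. \textbf{227} (2022), 857--961.

\bibitem[Dav05]{Davenport}
H.~Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}, second edition, Cambridge University Press, 2005.

\bibitem[EMM98]{EMM}
A.~Eskin, G.~Margulis and S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. (2) \textbf{147} (1998), 93--141.

\bibitem[FMT89]{FMT}
J.~Franke, Yu.~I. Manin and Yu.~Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. \textbf{95} (1989), 421--435.

\bibitem[G\"ot04]{Gotze}
F.~G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. \textbf{157} (2004), 195--226.

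\bibitem[Hoc23]{Hochfilzer}
L.~Hochfilzer, \emph{Systems of bihomogeneous forms of small bidegree}, arXiv:2305.16159.

\bibitem[KY26]{KY}
W.~Kim and K.~Yeon, \emph{On systems of quadratic forms in many variables}, arXiv:2611.40098.

\bibitem[Pey95]{Peyre}
E.~Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995), 101--218.

\bibitem[Sch16]{Schindler}
D.~Schindler, \emph{Manin's conjecture for certain biprojective hypersurfaces}, J. Reine Angew. Math. \textbf{714} (2016), 209--250.

\end{thebibliography}

\end{document}
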